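\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\M}{\mathcal M}
\newcommand{\A}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fB}{\mathfrak B}
\newcommand{\lieg}{\mathfrak g}
\newcommand{\lieh}{\mathfrak h}
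\newcommand{\liem}{\mathfrak m}
\newcommand{\liet}{\mathfrak t}
\newcommand{\liea}{\mathfrak a}
\newcommand{\sg}{\mathsf g}
\newcommand{\U}{\mathrm U}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\IP}{\mathrm{IP}}
\newcommand{\BM}{\mathrm{BM}}
\newcommand{\pH}{{}^p\mathcal H}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[Langlands duality for real Higgs bundles]{Langlands duality for the cohomology of real Higgs bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Using $p$-adic integration, we prove a topological mirror symmetry theorem for the real forms of any complex semisimple group, on a compact Riemann surface without marked points and with all strictly semistable Higgs bundles included. For the inner class of $\U^*(2n)$ we deduce an identity between intersection Betti numbers.
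\end{abstract}

\maketitle

\section{Introduction}

Fix a compact Riemann surface $X$ of genus $g\geq2$, with canonical bundle $K$. Let $G$ be a connected complex semisimple group and $\sigma$ a pinned automorphism with $\sigma^2=1$. This determines an inner class of real forms of $G$, whose Higgs bundles are fixed by the involution $(E,\varphi)\mapsto(\sigma E,-\sigma\varphi)$; see \cite{GR}. For example, $\GL(2n,\R)$ and $\U^*(2n)$ belong to one inner class. Moduli spaces of real Higgs bundles have mostly been studied one group at a time, by Hitchin's Morse theory \cite{Hi}, and mostly at the level of connected components \cite{Go,BGG,GM,ABC}. In this way Garc\'{\i}a-Prada and Oliveira \cite{GO} proved connectedness for $\U^*(2n)$. Here we show that, when an inner class is taken as a whole, the cohomology in all degrees obeys Langlands duality.

Let $\cC(G)$ be the set of $G$-conjugacy classes of those elements $s$ of the coset $G\sigma\subset G\rtimes\Z/2$ which lie in a compact subgroup. It is a compact polyhedron, and it is an alcove if $G$ is simply connected. Each $s$ defines a real form $G_s$ of the centralizer of $s^2$, with Cartan involution $\Ad(s)$. The points where $s^2$ is central give all the real forms of $G$ in the inner class.

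We twist Higgs fields by a line bundle $L$ which is either $K$ or \emph{large}, meaning of even degree greater than $2g-2$. Let $\M_s$ be the stack of semistable $L$-twisted $G_s$-Higgs bundles and $d_s$ its expected dimension. For $L=K$, its moduli space is homeomorphic to the character variety of $\pi_1X$ in $G_s$. Put
$$P_s(t)=\sum_{\mathcal Y\in\pi_0(\M_s)}\ \sum_i\dim H^{\BM}_{d_s-i}(\mathcal Y,\CC)\,t^{i+\delta(\mathcal Y)}.$$
The integer $\delta$, defined in \eqref{eq:delta}, is an invariant of Toledo type which vanishes when $s^2$ is central. The function $s\mapsto P_s$ is constant on the open cells $c$ of a finite decomposition of $\cC(G)$. For any such function $f$ we write $\int f\,d\chi=\sum_c(-1)^{\dim c}f(c)$. This does not depend on the decomposition.

\begin{theoremA}
Let $G$ be a connected complex semisimple group and $G^\vee$ its Langlands dual. For every inner class $\sigma$, and for $L=K$ or $L$ large,
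$$\int_{\cC(G)}P_s(t)\,d\chi(s)=\int_{\cC(G^\vee)}P_s(t)\,d\chi(s).$$
\end{theoremA}

The two sides are the analogues, for stacks with infinite stabilizers, of stringy Poincar\'e polynomials. The duality mixes the real forms and does not match them one by one (Example \ref{ex:rankone}). For the inner class of $\U^*(2n)$ the alternating signs can be removed and the stacks replaced by moduli spaces. If the moduli space $M$ of polystable $L$-twisted Higgs bundles for a real group $G_\R$ has dimension $d$, write $\IP(G_\R)=\sum_i\dim IH^{d+i}(M)\,t^i$. Below, $\mathrm S$ denotes the subgroup of determinant one and $\mathrm P$ the quotient by $\R^*$.

\begin{theoremB}
For $L$ large and every $n\geq1$,
\begin{multline*}
\IP(\SU^*(2n))+\sum_{m=0}^n\IP\bigl(\mathrm S(\GL(2m,\R)\times\U^*(2n-2m))\bigr)\\
=\sum_{m=0}^n\IP\bigl(\mathrm P(\GL(2m,\R)\times\U^*(2n-2m))\bigr).
\end{multline*}
\end{theoremB}

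For large $L$ both results are proved for sheaves on the whole Hitchin base, including its origin (Theorems \ref{thm:relative} and \ref{thm:IC}).

Topological mirror symmetry was conjectured by Hausel and Thaddeus \cite{HT} for $\SL(n,\CC)$ and $\PGL(n,\CC)$ in coprime degree, and was proved by Groechenig, Wyss and Ziegler \cite{GWZ1} and by Maulik and Shen \cite{MS}. For general dual groups, point counts are compared over the anisotropic locus in \cite{GWZ2} and for truncated Hitchin fibres in \cite{GP}. In all these cases the stabilizers are finite. A conjecture for the full semistable stack of a complex group is formulated in \cite{BDIKP}. The mirror symmetry usually attached to a real form is a different one: it regards the moduli space as a brane and predicts the support of the dual brane \cite{BS}. We know of no earlier statement of Theorem A or B.

We follow the $p$-adic method of \cite{GWZ1,GWZ2}, but apply it to a ramified quadratic twist of the Hitchin system. The generic fibres for $G$ and $G^\vee$ have equal volumes, and the real Higgs bundles appear in the special fibre. Infinite stabilizers are handled by an idea from \cite{GWZ3}: the twisted integral models of a generic point form a bounded convex subset of a Bruhat--Tits building. Taking its Euler characteristic produces the integral over $\cC(G)$. Integrals of this kind were used to define orbifold Euler characteristics in \cite{GLM}. We pass from large $L$ to $K$ by vanishing cycles, as is done for vector bundles in \cite{MS,KM}. Theorem B then follows by induction over Levi subgroups, using the integrality theorem of \cite{BDIKP}.

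\section{Higgs bundles for an inner class}\label{sec:higgs}

For the sake of the final induction, we let $G$ be any pinned connected complex reductive group. We also carry along a second pinned automorphism $\tau$, of finite order and commuting with $\sigma$. Theorem A needs only $\tau=1$. Write $T$, $\Lambda$, $W$ and $\Pi$ for the maximal torus, its cocharacter lattice, the Weyl group and the simple roots. The letter $\sigma$ also denotes the generator of $\Z/2$ in $G\rtimes\Z/2$, even if it acts trivially.

Both $\sigma$ and $\tau$ act on $G^\vee$. Fix a positive definite integral form $\kappa$ on $\Lambda$ which is invariant under $W$, $\sigma$ and $\tau$. It identifies $\liet$ with $\liet^\vee$, and it extends to nondegenerate invariant forms on $\lieg$ and $\lieg^\vee$.

Let $s\in G\sigma$ lie in a compact subgroup. For $j\in\R/\Z$, let $\lieg_j$ be the $e^{2\pi ij}$-eigenspace of $\Ad(s)$. Put
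$$H_s=Z_G(s),\qquad\lieh_s=\lieg_0,\qquad\liem_s=\lieg_{1/2}.$$
Then $H_s$ is the complexified maximal compact subgroup of $G_s$, and $\liem_s$ is its isotropy representation.

\begin{definition}
A $G_s$-Higgs bundle is a principal $H_s$-bundle $E$ on $X$ with a section $\varphi$ of $E(\liem_s)\otimes L$. A $G$-Higgs bundle or a $G_s$-Higgs bundle is semistable if, for every representation $V$ of $G$, the Higgs vector bundle $(E(V),\varphi)$ is semistable of degree zero.
\end{definition}

This is the usual semistability with parameter zero \cite{GGM,GR}. Write $E_j=E(\lieg_j)$, so that $E_{-j}=E_j^*$, and set
\begin{equation}\label{eq:delta}
d_s=(g-1)\dim\lieh_s+(\deg L+1-g)\dim\liem_s,\qquad\delta=-4\sum_{0<j<1}j\deg E_j.
\end{equation}

We now describe the cells of $\cC=\cC(G)$. Let $\liea=\Lambda_\R^\sigma$. By the classification of semisimple twisted conjugacy classes, $x\mapsto\exp(2\pi ix)\sigma$ identifies $\cC$ with $\liea/\Omega_\sigma$, where
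$$\Omega_\sigma=\tfrac12(1+\sigma)\Lambda\rtimes W^\sigma\ \subset\ \Omega=\tfrac12\Lambda\rtimes(W\rtimes\langle\sigma,\tau\rangle).$$
Choose a finite spanning set $\Xi$ of characters of $T$ which contains the roots and is stable under $W$, $\sigma$ and $\tau$. Let $\Sigma$ be the barycentric subdivision of the decomposition of $\Lambda_\R$ by the hyperplanes $\langle\lambda,x\rangle\in\frac12\Z$, $\lambda\in\Xi$. It is $\Omega$-invariant, and an element of $\Omega$ which preserves a simplex fixes it pointwise. Hence $\liea$ is a subcomplex, and its open simplices map injectively to $\cC$. Their images are our cells. The fixed set $\cC^\tau$ is a union of cells.

\begin{lemma}\label{lem:cells}
The group $H_s$, the space $\liem_s$ and the function $\delta$ on $\M_s$ are constant along each open simplex of $\liea$. If $n\in N_G(T)$ and $\Ad(n)\tau$ fixes one element $s$ of the simplex, then it fixes all of them.
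\end{lemma}

\begin{proof}
Let $x,x'$ lie in one open simplex, and let $s,s'$ be the corresponding elements. The eigenvalues of $\Ad(s)$ have the form $\pm1$ or $\pm e^{2\pi i\langle\beta,x\rangle}$ with $\beta$ a root. So $\lieh_s=\lieh_{s'}$ and $\liem_s=\liem_{s'}$.

Suppose that $n\in N_G(T)$ and that $\Ad(n)$ or $\Ad(n)\tau$ fixes $s$. Its action on $\liea$ is the linear part of an element of $\Omega$ fixing $x$. It therefore fixes $x'-x$, and hence $s'$. The torus $(T^\sigma)^\circ$ is maximal in $H_s$ and has centralizer $T$ in $G$, so $H_s=H_s^\circ\cdot(H_s\cap N_G(T))$. Thus $H_s=H_{s'}$.

It follows that the subtorus of $T$ tangent to the simplex acts by automorphisms on every object of $\M_s$. Its weight subbundles in $E(\lieg)$ are direct summands of a semistable Higgs bundle of degree zero, so they have degree zero. The change in $\delta$ from $x$ to $x'$ is a linear combination of these degrees.
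\end{proof}

\section{Moduli spaces}\label{sec:moduli}

In this section and the next, $L$ is large, so $\deg L\geq2g$.

\subsection{The Hitchin system}\label{ss:hitchin}
The stack $\M$ of semistable $G$-Higgs bundles is of finite type. It has a good moduli space $M$, which is projective over the Hitchin base $\A=H^0(X,(\liet\otimes L)/W)$; see \cite{Fa,Sch}. We denote all Hitchin maps by $h$. The form $\kappa$ identifies the bases for $G$ and $G^\vee$.

Deformations are governed by the complex $C^\bullet=[E(\lieg)\to E(\lieg)\otimes L]$; see \cite{BR}. For $x\in X$, the space $\mathbb H^2(C^\bullet(-x))$ is dual to the space of sections of $E(\lieg)\otimes KL^{-1}(x)$ commuting with $\varphi$. It vanishes by semistability, and so does $\mathbb H^2(C^\bullet)$. Hence $\M$ is smooth of dimension $d=\deg L\cdot\dim G$, and evaluation at $x$ is a smooth map $\M\to[\lieg/G]$. Irregular elements have codimension at least three in $\lieg$. So the complement of the locus $\M^{\rm reg}$ of everywhere regular Higgs fields has codimension at least two.

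We use the following facts from \cite{DG,Fa} and \cite[\S\S2, 4]{Ngo}. A point $\alpha\in\A$ defines a cameral cover $\tilde X_\alpha\to X$ and a smooth commutative group scheme $J_\alpha$ on $X$. The sections of $J_\alpha$ are the $W$-equivariant maps $\tilde X_\alpha\to T$ which take values in $\ker\beta$ at the fixed points of each reflection $s_\beta$. A square root of $L$ gives a Kostant section, which identifies the everywhere regular Higgs bundles over $\alpha$ with $J_\alpha$-torsors. The stack of these torsors is smooth over $\A$. Let $\A^\diamond$ be the dense open set where $\alpha$ is transverse to the discriminant. Over $\A^\diamond$ every Higgs bundle is regular and has automorphism group $Z(G)$, and those whose degree in $\pi_1G$ is torsion are stable points of $\M$.

In particular $h^{-1}(\A^\diamond)$ is dense in $\M$. The relative tangent complex of $\M^{\rm reg}\to\A$ is the pullback of $R\Gamma(X,\Lie J)[1]$. Trivialize the determinant of $R\Gamma(X,\Lie J)$ on the affine space $\A$, and choose a linear volume form $d\alpha$. Their product is a nowhere vanishing volume form on $\M^{\rm reg}$, and it extends to one on $\M$, which we call $\omega$. Since $\kappa$ identifies $\Lie J$ with $\Lie J^\vee$, we make the same choices for $G$ and $G^\vee$.

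\subsection{Fixed points and their weights}
Let $R\to\M$ be the $G$-torsor of framings of $E$ at a point $x_0\in X$. An automorphism of a semistable Higgs bundle is determined by its value at $x_0$. So $R$ is a smooth variety, and $\pi:R\to M$ is a good quotient. We let $\sigma$ act on $R$ by $(E,\varphi)\mapsto(\sigma E,-\sigma\varphi)$, and we let $\tau$ act without the sign. Then $G\rtimes\Z/2$ and $\tau$ act compatibly on $R$, $M$ and $\A$.

Let $s\in G\sigma$ have finite order. A point of $R^s$ carries an isomorphism between $(E,\varphi)$ and $(\sigma E,-\sigma\varphi)$ which equals $s$ at $x_0$. This isomorphism has finite order, so its conjugacy class is constant along $X$. It reduces $E$ to $H_s$ and forces $\varphi$ into $E(\liem_s)\otimes L$; compare \cite{GR}. Therefore
$$\M_s=[R^s/H_s]=[I_s/G],\qquad I_s=\{(s',v):s'\text{ is conjugate to }s,\ v\in R^{s'}\}.$$
This stack is smooth. Its good moduli space $M_s$ is finite over $M$ by Luna's finiteness theorem, so it is proper over $\A$.

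For $v\in R^s$, let $n_j$ be the multiplicity of the eigenvalue $e^{2\pi ij}$ of $s$ on the virtual representation $T_vR-\lieg$. Define $\nu(v)=\sum_{0<j\leq1}jn_j$. This is a locally constant function on $I_s$.

\begin{lemma}\label{lem:weight}
We have $2\nu=d+d_s+\delta$, and $\nu\equiv\frac12(g-1)\dim G\pmod\Z$.
\end{lemma}

\begin{proof}
The Higgs field preserves $E_j\oplus E_{j+1/2}$, which therefore has degree zero. By Riemann--Roch,
\begin{align*}
n_j&=\chi(E_{j+1/2}\otimes L)-\chi(E_j)\\
&=-2\deg E_j+(\deg L+1-g)\rk E_{j+1/2}+(g-1)\rk E_j.
\end{align*}
The rank terms are invariant under $j\mapsto-j$ and sum to $d$, while $n_0=d_s$. This gives the first formula. Next, $e^{2\pi i\nu}$ is the determinant of $s$ on $T_vR-\lieg$, which equals $(-1)^{\chi(E(\lieg)\otimes L)}(\det\Ad s)^{\deg L}$. Since $\det\Ad s=\pm1$ and $\deg L$ is even, the second formula follows.
\end{proof}

\subsection{Duality over the Hitchin base}
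Let $b:\A\to B$ be a finite $\tau$-invariant morphism. If $\mathcal F$ is a constructible complex on $B$, bounded below and with an action of $\tau$, put
$$[\mathcal F]_\tau=\sum_i\sum_\zeta\zeta\,[\pH^i(\mathcal F)_\zeta]\,t^i.$$
Here the subscript denotes the $\zeta$-eigenspace of $\tau$, and the coefficients lie in $K_0(\mathrm{Perv}\,B)\otimes\CC$. Direct images are always derived. For $s\in\cC^\tau$, the automorphism $\tau$ acts on $I_s$ and $G$, and hence on
$$\cP_s=(bh)_*\CC_{\M_s}[d_s-\delta].$$
By Lemma \ref{lem:cells}, the class $[\cP_s]_\tau$ is constant on cells. Kinjo \cite[Theorem 1.1 and Appendix A]{Ki} proved that direct image to a good moduli space, from a stack with affine diagonal, preserves purity and commutes with vanishing cycles. So $\cP_s$ is a direct sum of shifted simple perverse sheaves. Define
$$\Phi(G,\tau)=\int_{\cC(G)^\tau}[\cP_s]_\tau\,d\chi(s).$$

\begin{theorem}\label{thm:relative}
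For $L$ large, $\Phi(G,\tau)=\Phi(G^\vee,\tau)$.
\end{theorem}

Suppose that $Z(G)^{\sigma,\tau}$ is infinite. Then a circle in this group acts on $\cC^\tau$ by multiplication, without fixed points and preserving the integrand, so $\Phi(G,\tau)=0$. The same holds for $G^\vee$. We may thus assume in the next section that $Z(G)^{\sigma,\tau}$ is finite.

\section{The ramified twist and its volume}\label{sec:volume}

\subsection{Reduction to local fields}\label{ss:local}
We make three choices over $\CC$.

First, cover $M$ by finitely many affine open sets $U$ stable under $\sigma$ and $\tau$. Embed each $\pi^{-1}U$ as a closed subvariety of a representation $V_U$, equivariantly for $G$, $\sigma$ and $\tau$. Enlarge $\Xi$ so that it contains the weights of every $V_U$.

Second, choose a representative $s_c$ of finite order in each cell $c$. Let $N$ be an even common multiple of their orders.

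Third, a good quotient is universally submersive. By \cite[Theorem 3.1.9]{Vo}, there is a proper surjection $M_1\to M$ which lifts to $R$ Zariski locally on $M_1$.

Spread out these data, and the objects and properties of Section \ref{sec:moduli}, over a finitely generated subring $\mathfrak o\subset\CC$ containing $e^{2\pi i/N}$. Do this for both $G$ and $G^\vee$. By noetherian induction, there is an $e$ such that every point of $M$ with values in a field lifts to $M_1$ over an extension of degree at most $e$. We invert $e!$, $N$, $|W|$, the order of $\tau$, the discriminant of $\kappa$ and the number of components of the centres.

Let $\mathfrak o\to k$ be a homomorphism to a finite field of order $q$ and characteristic $p$. \emph{All varieties with an action of $\tau$ are given the $k$-structure in which Frobenius is composed with $\tau$.} Let $F=k(\!(\varpi)\!)$, let $F^t$ be its maximal tame extension, with ring of integers $\cO^t$, and let $\Gamma=\mathrm{Gal}(F^t/F)$. Twist the action of $\Gamma$ on $F^t$-points by composing with $\sigma$ those elements which change the sign of $\sqrt\varpi$. This gives $F$-forms $G'$, $R'$, $\A'$ and $\M'=[R'/G']$. The group $G'$ is quasi-split, and its centre is anisotropic by our assumption.

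Multiplying Higgs fields by $\sqrt\varpi$ turns the objects of $\M'$ into ordinary $G'$-Higgs bundles on $X_F$, for which there is a Kostant section. Every Galois invariant element of $\pi_1G$ is torsion. Hence the $F$-points of $\M'$ over $\alpha\in\A'^{\,\diamond}(F)$ form the groupoid of all torsors under the corresponding $F$-form of $J_\alpha$.

The group $H^0(X_F,J_\alpha)=Z(G')(F)$ is compact. The fibre of $\M'$ is a $Z(G')$-gerbe over a smooth proper group scheme, so $H^1(X_F,J_\alpha)$ is also a compact $F$-analytic group. The absolute value of our trivialization of $\det R\Gamma(X,\Lie J)$ gives a meaning to the ratio
$$\mu_G(\alpha)=\vol H^1(X_F,J_\alpha)\big/\vol H^0(X_F,J_\alpha).$$
For $a\in\A^\sigma(k)$, put
$$\vol_G(a)=\int\mu_G(\alpha)\,|d\alpha|,$$
where the integral is over those $\alpha\in\A'^{\,\diamond}(F)\cap\A(\cO^t)$ which reduce to $a$.

\subsection{An orbifold formula}
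The groupoid $\M'(F)$ is the disjoint union of the groupoids $[R_\xi(F)/G_\xi(F)]$, where $\xi$ runs over $H^1(F,G')$ and the subscript denotes twisting. By Steinberg's theorem we may take the cocycles $\xi$ to be unramified. Let $R_\xi(a)\subset R_\xi(F)$ be the preimage of the domain of integration above.

Let $\fB$ be the extended building of $G$ over $F_1=F^{\rm ur}(\sqrt\varpi)$. Its standard apartment is $\Lambda_\R$, with origin $o$, and $N_G(T)(F_1)$ acts on it through $\frac12\Lambda\rtimes W$. Thus $\Sigma$ extends to a triangulation of $\fB$ invariant under $G(F_1)\rtimes\Gamma$, in which the stabilizer of a simplex fixes it pointwise. By tame descent \cite{Pr}, the building $\fB_\xi$ of $G_\xi$ over $F$ is the fixed set of the $\xi$-twisted action of $\Gamma$, either on $\fB$ or on the building over $F^t$. In particular it is a locally finite subcomplex of $\fB$. Over $F^t$ the stabilizer of $o$ is $G(\cO^t)$, and a point $x\in\Lambda\otimes\Z_{(p)}$ equals $\varpi^{-x}o$.

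Let $v\in R_\xi(a)$. Since $M\to\A$ is proper, $\pi(v)\in U(\cO^t)$ for one of our open sets $U$. Define $C_v\subset\fB_\xi$ as the set of points at which $v$ lies in the Moy--Prasad lattice of $V_U$. Explicitly, write $\sg^{-1}v=\sum v_\lambda$ as a sum of weight vectors. On the apartment $\sg\Lambda_\R$ the condition is
\begin{equation}\label{eq:convex}
\mathrm{val}(v_\lambda)+\langle\lambda,x\rangle\geq0\quad\text{for all }\lambda.
\end{equation}
At a point $\sg o$ with $\sg\in G(F^t)$, it says that $\sg^{-1}v\in R(\cO^t)$.

\begin{lemma}\label{lem:convex}
The set $C_v$ is a nonempty, finite, convex subcomplex of $\fB_\xi$.
\end{lemma}

\begin{proof}
Any two points lie in an apartment, so \eqref{eq:convex} shows that $C_v$ is closed and convex. It is a subcomplex because $\lambda\in\Xi$ and the valuations on $F_1$ lie in $\frac12\Z$. The orbit of $v$ is closed and its stabilizer is $Z(G)$, so the orbit map $G/Z(G)\to V_U$ is finite. Hence $C_v$ is bounded modulo the central directions of the building. There are no such directions in $\fB_\xi$, as the centre is anisotropic.

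It remains to find a point. The integral point $\pi(v)$ lifts to $M_1$, and hence to an integral point $v_1$ of $R$, over an extension of degree at most $e<p$. Such an extension is tame. The transporter from $v_1$ to $v$ is a $Z(G)$-torsor, and so it has a point $\sg\in G(F^t)$. Then $\sg o$ satisfies \eqref{eq:convex}. The circumcentre of its finite $\Gamma$-orbit satisfies it too, by convexity, and it lies in $\fB_\xi$.
\end{proof}

\begin{proposition}\label{prop:orbifold}
For every $a\in\A^\sigma(k)$,
$$\vol_G(a)=\frac1{|G(k)|}\sum_{c\subset\cC^\tau}(-1)^{\dim c}\sum_{\substack{y\in I_{s_c}(k)\\h(y)=a}}q^{-\nu(y)}.$$
\end{proposition}

\begin{proof}
Give $G_\xi(F)$ the measure defined by an invariant volume form on $G_{\bar k}$. Give $R_\xi(F)$ the measure defined by the product of that form with $\omega$. Let $\Delta$ run over representatives of the $G_\xi(F)$-orbits of open simplices in $\fB_\xi$, with stabilizers $G_\Delta$. Consider the function
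$$\rho_\xi(v)=\sum_\Delta(-1)^{\dim\Delta}\,\frac{\mathbf 1_{\Delta\subset C_v}}{\vol G_\Delta}.$$
By Lemma \ref{lem:convex}, $\int_{G_\xi(F)}\rho_\xi(\sg v)\,d\sg=\chi(C_v)=1$. Integrate first along the orbits, then over $H^1(X_F,J_\alpha)$, and then over $\alpha$. We obtain
\begin{equation}\label{eq:unfold}
\vol_G(a)=\sum_\xi\int_{R_\xi(a)}\rho_\xi=\sum_{\xi,\Delta}(-1)^{\dim\Delta}\,\frac{\vol\{v\in R_\xi(a):\Delta\subset C_v\}}{\vol G_\Delta}.
\end{equation}
We shall see that the last sum has finitely many terms, all finite. This justifies the use of Fubini's theorem.

We first list the pairs $(\xi,\Delta)$. Put $u=\varpi^{1/N}$, and let $\zeta\in k$ be the image of $e^{2\pi i/N}$. Choose a generator $\gamma_0$ of tame inertia with $\gamma_0u=\zeta^{-1}u$, and a Frobenius element fixing $u$. A point $\sg o\in\fB_\xi$ transforms $\xi$ into a cocycle $\xi'$ with values in $G(\cO^t)$. This identifies the pairs consisting of $\xi$ and an orbit of such points with the set
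$$H^1(\Gamma,G(\cO^t))=H^1(\Gamma,G(\bar k)).$$
The equality holds because $G$ is smooth and inertia is tame. Call the conjugacy class of $\xi'_{\gamma_0}\sigma$ in $G(\bar k)\sigma$ the \emph{type} of the point.

Every simplex of $\fB_\xi$ is a $G'(F^{\rm ur})$-translate of a simplex of $\liea$, and a translate of $x=\varpi^{-x}o$ has type $\exp(2\pi ix)\sigma$. So each $\Delta$ contains exactly one point whose type is one of the $s_c$. We then have $\dim\Delta=\dim c$, and $G_\Delta$ is the stabilizer of that point. By Lang's theorem, a cocycle in $G(\bar k)$ can be made trivial on Frobenius. Since $q\equiv1\pmod N$, the pairs $(\xi,\Delta)$ of type $s_c$ therefore correspond to the $G(k)$-orbits of $k$-points $s'$ in the conjugacy class of $s_c$. Such points exist only if $c\subset\cC^\tau$.

Fix such an $s'$. Up to a null set, the set in the numerator of \eqref{eq:unfold} consists of the $v\in R(k[\![u]\!])$ with $s'v(\zeta^{-1}u)=v(u)$ and $h(v(0))=a$. Fix $v(0)\in R^{s'}(k)$, and linearize the action of $s'$ on the formal neighbourhood of this point. A coordinate along an eigenvector with eigenvalue $e^{2\pi ij}$, where $0<j\leq1$, ranges over $\varpi^jk[\![\varpi]\!]$. This set has volume $q^{-j}$. The same computation applies to $G_\Delta$, whose reduction is $H_{s'}(k)$. So the ratio in \eqref{eq:unfold} equals
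$$\frac1{|H_{s'}(k)|}\sum_{v_0\in R^{s'}(k),\ h(v_0)=a}q^{-\nu(v_0)}.$$
Summing over the orbits of $s'$ gives the result.
\end{proof}

\subsection{Volumes of dual fibres}
The next statement is a form of the duality of \cite{DP,CZ}, used as in \cite{GWZ2}. We prove it directly, because our group may be ramified and have infinite centre.

\begin{proposition}\label{prop:dual}
For every $\alpha\in\A'^{\,\diamond}(F)$ we have $\mu_G(\alpha)=\mu_{G^\vee}(\alpha)$.
\end{proposition}

\begin{proof}
Write $J=J_\alpha$. The isogeny $T\to T^\vee$ given by $2\kappa$ induces a homomorphism $\iota:J\to J^\vee$. It has an inverse up to multiplication by an integer prime to $p$. For $i=0,1$, the group $H^i(X_F,J)$ is the product of a pro-$p$ group and a finite group of order prime to $p$. The map $\iota$ is an isomorphism on the pro-$p$ factors, and it respects our trivializations up to a power of $2$. So these factors contribute equally to $\mu_G$ and $\mu_{G^\vee}$.

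Fix a prime $\ell\neq p$, and let $h^i$ and $h^i_\vee$ be the orders of the $\ell$-parts of $H^i(X_F,J)$ and $H^i(X_F,J^\vee)$. We must show that $h^1/h^0=h^1_\vee/h^0_\vee$. For $n$ a power of $\ell$, let $\cK_n=R\mathcal Hom(\Z/n,J)$, which is the complex of \'etale sheaves $[J\xrightarrow{n}J]$ in degrees $0$ and $1$. Define $\cK_n^\vee$ from $J^\vee$ in the same way. We claim that
\begin{equation}\label{eq:verdier}
\cK_n^\vee\cong R\mathcal Hom_{\Z/n}(\cK_n,\mu_n^{\otimes2}).
\end{equation}

Let $j$ be the inclusion of the complement of the branch points. On this open set $\cK_n$ and $\cK_n^\vee$ are local systems, with fibres $\Lambda\otimes\mu_n$ and $\Lambda^*\otimes\mu_n$, and \eqref{eq:verdier} is clear. Now work on the strict henselization at a branch point, with root $\beta$. Since $\langle\beta,\beta^\vee\rangle=2$, there are two cases, up to exchanging $G$ and $G^\vee$.

Suppose that $\beta$ and $\beta^\vee$ are both primitive. Then $T^{s_\beta}=\ker\beta$ is connected. So $J$ has connected fibres and contains all equivariant maps to $T$. Hence $\cK_n=J[n]$ is the underived direct image under $j$ of its restriction. The same holds for $\cK_n^\vee$, and these two sheaves are dual by \cite[Dualit\'e, Th\'eor\`eme 1.3]{De}.

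Suppose instead that $\beta^\vee=2\lambda$. Then $\Lambda=\Z\lambda\oplus\ker\beta$. Up to dual split tori, $J^\vee$ is the N\'eron model of the norm one torus of the ramified double cover, and $J$ is its identity component. The special fibre of this N\'eron model is $\{\pm1\}\times\mathbb G_a$. Let $\mathbb L$ be the $n$-torsion of the norm one torus. The identity component contributes $j_!\mathbb L$ to $\cK_n$. The full model contributes $Rj_*\mathbb L$ to $\cK_n^\vee$: the natural map is bijective in degree zero, and in degree one it is the Kummer injection between two groups of order $\gcd(2,n)$. These two complexes are dual.

In either case the complex is, locally, a sheaf without punctual sections or the dual of such a sheaf. So it has no negative self-extensions, and its endomorphisms are determined generically. The local isomorphisms are therefore unique. They glue, compatibly with $n$, and \eqref{eq:verdier} follows.

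Put $H^i=\varprojlim H^i(X_F,\cK_n)$, and define $H^i_\vee$ likewise. We have exact sequences
$$0\to H^{i-1}(X_F,J)/n\to H^i(X_F,\cK_n)\to H^i(X_F,J)[n]\to0.$$
They show that $H^0=0$, that $|H^1|=h^0$, and that the torsion subgroup of $H^2$ has order $h^1$. By \eqref{eq:verdier}, Poincar\'e duality and local Tate duality, the complexes computing $H^\bullet$ and $H^\bullet_\vee$ are $\Z_\ell$-dual up to a shift by $4$. So $H^i$ is finite for $i\neq2$. Tate's Euler characteristic formula says that a finite $\ell$-primary Galois module of $F$ has multiplicative Euler characteristic one. It implies that $H^2$ is finite as well. Then $H^i$ is Pontryagin dual to $H_\vee^{5-i}$, and
$$\varepsilon:=\prod_i|H^i|^{(-1)^i}=\frac{h^1}{h^0}\cdot\frac{h^0_\vee}{h^1_\vee}.$$
The corresponding number for $G^\vee$ is $\varepsilon^{-1}$. But the map induced by $\iota$ on $\varprojlim R\Gamma(X_{\bar F},\cK_n)$ has a cone with finite cohomology. By Tate's formula again, the two numbers are equal. Hence $\varepsilon=1$.
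\end{proof}

\subsection{Return to the complex numbers}
Let $Y$ be a quasi-projective variety with an action of $\tau$, and let $f:Y\to B$ be invariant. Using the weights of mixed Hodge modules, put
$$\langle Y\rangle=\sum_{i,m}(-1)^{i+m}\,[\mathrm{gr}^W_m\,\pH^i(f_!\CC)]_\tau\,t^m.$$
This is additive in $Y$, and $\langle Y\times\mathbb A^1\rangle=t^2\langle Y\rangle$. It equals $[f_!\CC]_\tau$ when $f_!\CC$ is pure of weight zero. The following is a standard argument of Katz type.

\begin{lemma}\label{lem:katz}
Suppose that, for some spreading out and all $\mathfrak o\to k$, the fibres of $Y$ and $Y'$ over each point of $B(k)$ have equally many $\tau$-twisted $k$-points. Then $\langle Y\rangle=\langle Y'\rangle$.
\end{lemma}

\begin{proof}
By equivariant compactification and resolution, $[Y]-[Y']$ is a difference of classes of smooth varieties proper over $B$. After enlarging $\mathfrak o$, we may thus assume that $Y$ and $Y'$ are of this kind. The twisted point count is then the trace function of $\sum(-1)^i\zeta\,[\pH^i(f_*\overline{\mathbb Q}_\ell)_\zeta]$. The trace functions of distinct simple perverse sheaves, taken over all finite extensions of $k$, are linearly independent by Chebotarev's theorem. Moreover $\pH^i$ is pure of weight $i$. So the classes for $Y$ and $Y'$ agree for each $i$ separately. By \cite[\S6.1]{BBD}, the same holds over $\CC$.
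\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:relative}]
Proposition \ref{prop:dual} gives $\vol_G(a)=\vol_{G^\vee}(a)$. Both $|G(k)|$ and $\langle G\rangle$ depend only on the action of $\tau$ on the $W$-invariant polynomials, so they are the same for $G^\vee$. By Lemma \ref{lem:weight}, there is a $\nu_0$ such that $\nu_0-\nu$ is always a nonnegative integer, for both groups. Then $q^{\nu_0-\nu}$ counts the points of an affine space. Proposition \ref{prop:orbifold} and Lemma \ref{lem:katz} show that
$$\sum_{c\subset\cC^\tau}(-1)^{\dim c}\sum_\nu t^{2\nu_0-2\nu}\langle I_{s_c}^\nu\rangle$$
is the same for $G$ and $G^\vee$. Here the superscript selects the components with the given value of $\nu$.

The Leray spectral sequence of the $G$-torsor $I_s^\nu\to\M_s^\nu$, together with Kinjo's purity theorem, gives
$$\langle I_s^\nu\rangle=\langle G\rangle\,[(bh)_!\CC_{\M_s^\nu}]_\tau$$
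as series in $t^{-1}$. Cancel $\langle G\rangle$ and apply Verdier duality. The dual of $(bh)_!\CC_{\M_s}[2\nu]$ is $(bh)_*\CC_{\M_s}[2d_s-2\nu]$, which is $\cP_s[-d]$ by Lemma \ref{lem:weight}. This proves the theorem for $\tau^{-1}$, and $\tau$ was arbitrary.
\end{proof}

\section{The canonical twist}\label{sec:canonical}

Take distinct points $x_1,x_2\in X$, and let $L=K(x_1+x_2)$, which is large. Write $\kappa(z)=\kappa(z,z)$. The function
$$Q(\varphi)=\kappa(\Res_{x_1}\varphi)-\kappa(\Res_{x_2}\varphi)$$
comes from a function on $\A$, which is the same for $G$ and $G^\vee$. Let $\phi_Q$ be its vanishing cycle functor, normalized so as to preserve perverse sheaves. We indicate the twist by a superscript.

\begin{proposition}\label{prop:vanishing}
There are isomorphisms
$$H^i\bigl(\M_s^L,\phi_Q\CC[d_s^L]\bigr)\cong H^{\BM}_{d_s^K-i}(\M_s^K)$$
which respect the decompositions by the topological type of $E$.
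\end{proposition}

\begin{proof}
Write $\liem=\liem_s$. Let $\mathcal N$ be an open substack of finite type of the stack of $H_s$-bundles, containing the images of $\M_s^K$ and $\M_s^L$. Choose a reduced divisor $D=x_1+x_2+D'$ such that $H^1(E(\liem)\otimes K(D))=0$ on $\mathcal N$. Let $\cW$ and $\cU$ be the vector bundles on $\mathcal N$ with fibres $H^0(E(\liem)\otimes K(D))$ and $E(\liem)|_D$. Let $r=(r_1,r_2,r'):\cW\to\cU$ be the residue map. By Serre duality, the kernel of its transpose is $H^0(E(\liem))$, after any base change. On $(\cW\oplus\cU)\times\mathbb A^1$ consider the function
$$f(\psi,z,c)=f_c(\psi,z)=\kappa(r\psi,z)+c\bigl(\kappa(z_1)-\kappa(z_2)\bigr).$$
We compare $c=0$ with $c=1$.

\emph{The critical locus.} The derivative in $\psi$ vanishes exactly when $z=y|_D$ with $y\in H^0(E(\liem))$. Then $\kappa(y)$ is constant on $X$, so the derivative in $c$ vanishes too. Let $\eta\in H^0(L)$ have residues $1$ and $-1$ at $x_1$ and $x_2$. The derivative in $z$ then vanishes exactly when $\psi=\varphi-2cy\eta$ with $\varphi\in H^0(E(\liem)\otimes K)$.

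Finally, represent a first order deformation of $E$ by a Laurent tail $\epsilon$ in $E(\lieh_s)$ at a point $x\notin D$. By the residue theorem, the derivative of $f$ in this direction is
$$\pm\Res_x\kappa([\epsilon,\psi],y)=\pm\Res_x\kappa(\epsilon,[\varphi,y]).$$
These computations hold over any affine base. So the critical locus of $f$ is $\cZ\times\mathbb A^1$ as a stack, where $\cZ$ parametrizes the triples $(E,\varphi,y)$ with $[\varphi,y]=0$.

\emph{Independence of $c$.} The pointwise Euler characteristic of $\phi_f\CC$ is, up to sign, the Behrend function of the critical locus \cite[\S1.2]{Be}. It is therefore pulled back from $\cZ$. The singular support of a perverse sheaf is determined by this function. By \cite[Proposition 5.4.5]{KS}, it follows that $\phi_f\CC$ is itself pulled back from $\cZ$.

The quadratic form $\kappa(z_1)-\kappa(z_2)$ lies in the ideal generated by the transpose of $r$. So on an affine chart of $\mathcal N$ it equals $\kappa(rSz,z)$ for some linear map $S:\cU\to\cW$, and there $f(\psi,z,c)=f_0(\psi+cSz,z)$. Hence the restriction of $\phi_f\CC$ to a given value of $c$ is $\phi_{f_c}\CC$. We conclude that $\phi_{f_0}\CC\cong\phi_{f_1}\CC$ on $\cZ$.

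\emph{Semistability.} A semistable Higgs vector bundle of degree zero with an endomorphism $y$ has a filtration whose graded pieces are semistable of degree zero, with $y$ acting on each by a scalar. Adding a multiple of $y\eta$ to the Higgs field therefore preserves semistability. So the open substack $\cZ^\circ$ on which $(E,\varphi)$ is semistable is also the one on which $(E,\varphi-2y\eta)$ is semistable.

\emph{The two ends.} Let $m=\dim(\cW\oplus\cU)$. The function $f_0$ is linear in $z$. Dimensional reduction \cite[Theorem A.1]{Da} computes the compactly supported vanishing cohomology of such a function from the zero locus of its coefficients. It gives
$$H^i_c(\cZ^\circ,\phi_{f_0}\CC[m])=H_c^{i+d_s^K}(\M_s^K).$$
On the other hand,
$$f_1=\kappa(z_1+\tfrac12r_1\psi)-\kappa(z_2-\tfrac12r_2\psi)-\tfrac14Q(\psi)+\kappa(r'\psi,z').$$
The first two terms form a nondegenerate quadratic form. By the Thom--Sebastiani theorem, they contribute only a shift and the product of the orientation local systems of $E(\liem)_{x_1}$ and $E(\liem)_{x_2}$. This product is trivial, because $X$ is connected.

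Now consider the last two terms. The section $r'$ cuts out $\M_s^L$ transversally in an open subset of $\cW$, since $\mathbb H^2(C^\bullet)=0$. Restrict the constant sheaf to $r'\psi=0$, take vanishing cycles, and push forward with compact supports along $z'$. This gives a morphism to a shift of $\phi_Q\CC_{\M_s^L}$, and we can check locally that it is an isomorphism. Locally $r'$ is part of a coordinate system, and a translation of $z'$ makes the term $Q$ independent of $r'$. The assertion then follows from Thom--Sebastiani and dimensional reduction. Thus
$$H^i_c(\cZ^\circ,\phi_{f_1}\CC[m])=H^i_c(\M_s^L,\phi_Q\CC[d_s^L]).$$
Verdier duality finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem A]
Apply Theorem \ref{thm:relative} with $\tau=1$ and $B=\A$. Move the cells of odd dimension to the opposite sides. As the complexes $\cP_s$ are semisimple, we obtain an isomorphism between two direct sums of them. For large $L$, take cohomology. For the twist $K$, take $L=K(x_1+x_2)$ and apply $H^*(\A,\phi_Q(-))$. The functor $\phi_Q$ commutes with $h_*$ by \cite{Ki}, so Proposition \ref{prop:vanishing} gives the result.
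\end{proof}

\begin{example}
Here is a consistency check, which is not used in the proofs. Take $L=K$ and $G=\Sp(4,\CC)$. Suppose that all connected components involved are irreducible of the expected dimension. The coefficient of $t^{-10(g-1)}$ then counts the components with $d_s-\delta=10(g-1)$. Put $c_g=6\cdot2^{2g}+8g-13$.

On the side of $G$, the compact form occurs twice and $\Sp(2,2)$ once, each with one component. The group $\Sp(4,\R)$ has $c_g$ components \cite{Go,GM}. Two classes with $G_s=\SL(2,\R)\times\SU(2)$ contribute $2^{2g}$ components each, with $\delta=-4(g-1)$.

On the dual side, $\SO(5)$, $\SO(1,4)$ and $\SO(2,3)$ have $2$, $2^{2g+1}$ and $c_g$ components \cite{ABC}. One maximal component for $\SO^*(4)$ has $\delta=-4(g-1)$. Both totals are $c_g+2^{2g+1}+3$.
\end{example}

\section{Intersection cohomology for the inner class of $\U^*(2n)$}\label{sec:IC}

Let $L$ be large again.

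\subsection{Balanced inner classes}
Call $(G,\sigma)$ \emph{balanced} if $\deg E_j=0$ for all $s$, all objects of $\M_s$ and all $j$. In that case $\delta=0$.

\begin{lemma}\label{lem:balanced}
Let $G$ be isogenous to $\SL(r,\CC)$, and let $\sigma$ define the inner class of $\SL(r,\R)$. Then $(G,\sigma)$ is balanced.
\end{lemma}

\begin{proof}
Write $E(\lieg)=\mathrm{End}_0V$, with $(V,\varphi)$ semistable. Then $s$ acts as minus the adjoint with respect to a nondegenerate bilinear form $V\otimes V\to L_0$, where $L_0$ is a line bundle. The automorphism of $V$ which compares this form with its transpose is semisimple and commutes with $\varphi$. So its eigenbundles $V_\lambda$ all have the same slope.

The adjoint maps $\Hom(V_\lambda,V_\mu)$ to $\Hom(V_{1/\mu},V_{1/\lambda})$. If these two summands are different, the eigenbundles of $s$ on their sum are isomorphic to $\Hom(V_\lambda,V_\mu)$, which has degree zero. If they coincide, the summand is $V_\lambda^*\otimes V_\lambda^*\otimes L_0$, and the eigenbundles are its symmetric and alternating parts. These have the slope of the whole summand, which is zero.
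\end{proof}

Assume that $(G,\sigma)$ is balanced, and let $D$ be a torus of automorphisms of an object of $\M_s$. Multiplying $s$ by a general element of finite order in $D$, we see that the joint eigenbundles of $s$ and $D$ in $E(\lieg)$ have degree zero. This has two consequences. First, for every $\sigma$-stable subset $I\subset\Pi$, the Levi subgroup $G_I$ is balanced. Second, Riemann--Roch shows that at a closed point $y$ of $\M_s$,
\begin{equation}\label{eq:tangent}
T_y\M_s\cong\Lie\Aut(y)\oplus\lieh_s^{\oplus(g-1)}\oplus\liem_s^{\oplus(\deg L+1-g)}
\end{equation}
as a representation of $\Aut(y)^\circ$. This representation is orthogonal.

\subsection{The decomposition by Levi subgroups}
We recall the integrality theorem \cite[Theorem 1.2.7, \S4.4 and \S8.2.4]{BDIKP}. Let $\mathcal Y$ be a smooth quotient stack with good moduli space $\pi_{\mathcal Y}:\mathcal Y\to Y$. Assume that the tangent space at each closed point is an orthogonal representation of the identity component of the stabilizer.

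Consider objects of $\mathcal Y$ equipped with an action, with finite kernel, of a torus $D$, where $D$ is taken up to isogeny. By a \emph{face} we mean a connected component $\mathcal Y_\theta$ of the stack of such objects, on which the image of $D$ has finite index in the stabilizer of a general closed point. Let $Y_\theta$ be its good moduli space. The theorem says that Hall induction is an isomorphism
\begin{equation}\label{eq:integrality}
\bigoplus_\theta\bigl(\IC_{Y_\theta}\otimes H^*(BD)[-\dim D]\otimes\mathrm{sgn}_\theta\bigr)^{\Aut\theta}\ \cong\ \pi_{\mathcal Y*}\CC[\dim\mathcal Y].
\end{equation}
The sum is over isomorphism classes of faces, and each term is pushed forward to $Y$.

Hall induction is pull and push through a stack of filtered objects, which depends on a chamber of cocharacters of $D$. On perverse cohomology, a change of chamber multiplies it by $(-1)^e$. Here $e$ is the virtual rank of the part of the tangent complex whose weights change from positive to negative. This defines $\mathrm{sgn}_\theta$. The map also involves lifts of $H^2(BD)$ to $H^2(\mathcal Y_\theta)$. By averaging these lifts, we can make \eqref{eq:integrality} compatible, on perverse cohomology, with an automorphism of $\mathcal Y$ of finite order.

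Put $D_G=(Z(G)^\sigma)^\circ$ and $D_I=D_{G_I}$. Call a component of $M_s$ \emph{primitive} if $D_G$ has finite index in the automorphism group of its general point. Let $\IC_s^\circ$ be the perverse intersection complex of the union of the primitive components, and set
$$\Psi(G,\tau)=\int_{\cC(G)^\tau}[(bh)_*\IC^\circ_s]_\tau\,d\chi(s).$$

Suppose that $I$ is $\sigma$-stable, that $w\in W^\sigma$ and that $w\tau I=I$. The Tits lift $\dot w$ is fixed by $\sigma$, and it carries the pinning of $G_{\tau I}$ to that of $G_I$. So $\tau_w=\Ad(\dot w)\tau$ is a pinned automorphism of $G_I$, of finite order and commuting with $\sigma$. The map from the Hitchin base of $G_I$ to $B$ is finite and $\tau_w$-invariant. Let $l(w)$ be the length of $w$ in $W$, and let $n_I$ be the number of $w'\in W^\sigma$ with $w'I\subset\Pi$.

\begin{proposition}\label{prop:levi}
If $(G,\sigma)$ is balanced, then
$$\Phi(G,\tau)=\sum_{I=\sigma I}\frac1{n_I}\sum_{\substack{w\in W^\sigma\\w\tau I=I}}\frac{(-1)^{(g-1)l(w)}\,t^{\dim D_I}}{\det(1-t^2w\tau\mid\Lie D_I)}\,\Psi(G_I,\tau_w).$$
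\end{proposition}

\begin{proof}
By \eqref{eq:tangent}, we may apply \eqref{eq:integrality} to $\M_s$. Consider a face, with torus $D\subset H_s$. Conjugate in $G$ so that a general cocharacter of $D$ is dominant. This cocharacter commutes with an element of $G\sigma$, so it is fixed by $\sigma$. Hence $Z_G(D)=G_I$ with $I=\sigma I$, the element $s$ becomes some $s'\in G_I\sigma$, and $D\subset D_I$. The face is a component of the stack $\M_{s'}$ for $G_I$. Since $D_I$ acts on all its objects, we have $D=D_I$ and the component is primitive. Conversely, every such component is a face.

The isomorphisms between faces in this standard position are given by the elements $w\in W^\sigma$ with $wI\subset\Pi$, acting through $\dot w$. Thus the standard faces form a finite groupoid, in which $n_I$ arrows leave each object with label $I$. The left side of \eqref{eq:integrality} is the space of invariants of this groupoid. The trace of $\tau$ on it is a sum over objects $\theta$ and arrows $w:\tau\theta\to\theta$. Each term is $1/n_I$ times the trace of $\tau_w$ on the summand of $\theta$. The factor $H^*(BD_I)[-\dim D_I]$ gives the power of $t$ and the determinant.

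It remains to compute the sign. Use the dominant chambers, which $\tau$ respects. Let $e_j$ be the dimension of the part of $\lieg_j$, for the element $s'$, on which $D_I$ has weights $\beta>0$ with $w\tau\beta<0$. Then $\sum_je_j=l(w)$. Since $\tau_w$ fixes the class of $s'$ in $G_I\sigma$, it permutes the weights of $\lieg_j$ with their multiplicities. So as many weights change from negative to positive as from positive to negative. As $\lieg_{-j}=\lieg_j^*$, this gives $e_{-j}=e_j$. Therefore
$$e=(g-1)e_0+(\deg L+1-g)e_{1/2}\equiv(g-1)\,l(w)\pmod2.$$

Finally, integrate over $s\in\cC(G)^\tau$. The maps $\cC(G_I)^{\tau_w}\to\cC(G)^\tau$ are piecewise linear with finite fibres. So summing over $s'$ and then integrating over $s$ is the same as integrating over $s'$.
\end{proof}

\begin{theorem}\label{thm:IC}
If $(G,\sigma)$ and $(G^\vee,\sigma)$ are balanced, then $\Psi(G,\tau)=\Psi(G^\vee,\tau)$. If moreover $G$ is semisimple, there is an isomorphism of complexes on $\A$,
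$$\bigoplus_{s\in\cC(G)}h_*\IC_s^\circ\ \cong\bigoplus_{s\in\cC(G^\vee)}h_*\IC_s^\circ,$$
with finitely many nonzero summands on each side.
\end{theorem}

\begin{proof}
The coefficients in Proposition \ref{prop:levi} are the same for $G$ and $G^\vee$, and the pairs $(G_I,\tau_w)$ correspond under duality. By induction on $|\Pi|$, the terms with $I\neq\Pi$ agree. The sums agree by Theorem \ref{thm:relative}. The only term with $I=\Pi$ is an invertible multiple of $\Psi(G,\tau)$. This proves the first assertion.

Now let $G$ be semisimple, and take $\tau=1$ and $B=\A$. On a cell of positive dimension, a nontrivial torus acts on every object, so $\IC_s^\circ=0$. Thus $\Psi(G,1)$ is a sum over vertices, with no signs. The complexes $h_*\IC_s^\circ$ are semisimple by the decomposition theorem, so equality of classes gives an isomorphism.
\end{proof}

\begin{proof}[Proof of Theorem B]
By Lemma \ref{lem:balanced}, Theorem \ref{thm:IC} applies to $G=\SL(2n,\CC)$ and $G^\vee=\PGL(2n,\CC)$. The coset $G\sigma$ is the space of bilinear forms on $\CC^{2n}$ of determinant one, with $G$ acting by change of basis. The coset $G^\vee\sigma$ is the space of nondegenerate forms up to scalars.

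Suppose that the operator comparing a form with its transpose has an eigenvalue $\lambda\neq\pm1$. Scaling the eigenspaces of $\lambda$ and $\lambda^{-1}$ inversely gives a central torus of $H_s$ which acts trivially on $\liem_s$. Then there is no primitive component. Otherwise the form is the sum of a symmetric form of rank $2m$ and an alternating form of rank $2n-2m$.

For $G^\vee$ there is one such class for each $m$, and
$$G_s=\mathrm P(\GL(2m,\R)\times\U^*(2n-2m)).$$
For $G$ there is one class for each $m>0$, since the form has an isometry of determinant $-1$. For $m=0$ there are two classes, distinguished by the Pfaffian. In all cases
$$G_s=\mathrm S(\GL(2m,\R)\times\U^*(2n-2m)).$$

For these $s$ every component is primitive. Indeed, at a closed point $y$ the representation \eqref{eq:tangent} contains two copies of $\Lie\Aut(y)$. A general pair in them has a closed orbit, and its stabilizer in $\Aut(y)^\circ$ is the centre. The connected centre acts on $\lieh_s\oplus\liem_s$ with finite kernel, because $s$ acts by $-1$ on the centre of this Lie algebra. Its weights are symmetric about zero. So a general point of $T_y\M_s$ has a closed orbit and a finite stabilizer, and Luna's slice theorem gives the claim. Taking cohomology in Theorem \ref{thm:IC} finishes the proof.
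\end{proof}

\begin{example}\label{ex:rankone}
For $n=1$, Theorem B reads
$$\IP(\SL(2,\R))-\IP(\PGL(2,\R))=\IP(\SO(3))-2\,\IP(\SU(2)).$$
Let $g=2$. The moduli space for $\SU(2)$ is $\mathbb P^3$. The two components for $\SO(3)$ have the rational cohomology of $\mathbb P^3$ and of a smooth intersection of two quadrics in $\mathbb P^5$. So the right side is the constant $4$. The moduli spaces for the two split groups therefore have the same intersection Betti numbers except in the middle degree, where the compact forms account for the difference.
\end{example}

\end{document}
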